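\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\bu}{\mathbf u}
\newcommand{\de}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Global Attraction for Klein--Gordon Equations\\ with Generic Nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

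\begin{document}
\maketitle

\begin{abstract}
We study large solutions to undamped semilinear Klein--Gordon equations in up to three space dimensions. Let the nonlinearity be smooth, compactly supported in the space variable, and generic in the sense of Baire. Then every solution that is bounded in the energy space converges in local energy norms. It tends to a stationary state if the field is real, and to the set of solitary waves if the field is complex and the equation is $U(1)$-invariant. This proves Komech's global attraction conjecture for these two classes of equations.

For real radial solutions in $\R^3$ the nonlinearity need not be localized. For instance, the conclusion holds for the focusing cubic equation after a generic perturbation supported in an arbitrarily small ball.

The proofs use an analogue of a regularity result of I.~Kmit and L.~Recke, with periodic solutions replaced by solutions that emit no radiation. Such solutions are smooth in time, with uniform bounds. These bounds are incompatible with the radiation that a small, sharply concentrated change of the nonlinearity causes in an oscillating solution.
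\end{abstract}

\section{Introduction}

Our subject is the behavior, as $t\to\infty$, of solutions to
\begin{equation}\label{KG}
\de_t^2u-\Delta u+m^2u+f(x,u)=0,\qquad x\in\R^n,
\end{equation}
where $m>0$ and $n\in\{1,2,3\}$. We treat real fields and phase invariant complex fields, that is, the two cases
\[
\text{(R)}\quad u\in\R,\ \ I(u):=u,\qquad\qquad
\text{(C)}\quad u\in\C=\R^2,\ \ I(u):=|u|^2.
\]
A real potential $V=V(x,s)$ defines the nonlinearity $f_V(x,u):=\nabla_u[V(x,I(u))]$. We fix a ball $B=\{|x|<R\}$ and a potential such that
\begin{equation}\label{growth}
V\in C^\infty(\R^n\times\R),\qquad |\de_uf_V(x,u)|\le C(1+|u|^q),
\end{equation}
where $q\ge2$, and $q=2$ if $n=3$. Let $\W$ be the Fr\'echet space of smooth real functions $W$ on $\R^n\times\R$ that vanish for $|x|\ge R$ and are bounded together with each of their derivatives. We consider \eqref{KG} with
\[
f=f_{V+W},\qquad W\in\W.
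\]
A statement holds \emph{for generic $W$} if it holds on a countable intersection of open dense subsets of $\W$. Such an intersection is dense.

Put $\La:=(m^2-\Delta)^{1/2}$ and $\E:=H^1(\R^n)\times L^2(\R^n)$. For $\rho>0$ and $\bu=(u,v)\in\E$ we use the seminorms
\[
\|\bu\|_\rho:=\|u\|_{H^1(|x|<\rho)}+\|v\|_{L^2(|x|<\rho)},\qquad
\|\bu\|_*:=\|\nabla u\|_{L^2(\R^n)}+\|\nabla\La^{-1}v\|_{L^2(\R^n)}.
\]
A \emph{bounded solution} is a solution $u$ for which $\bu:=(u,\de_tu)$ is continuous and bounded from $[0,\infty)$ into $\E$. A \emph{free wave} is a finite energy solution with $f=0$. In case (C), a \emph{solitary wave} is a solution $e^{-i\om t}\phi(x)$ with $\om\in\R$ and $\phi\in H^1$. We write $\mathcal S$ for the set of the corresponding states $(\phi,-i\om\phi)$.

The first result is about localized nonlinearities:
\begin{equation}\label{loc}
V(x,s)=0\quad\text{for }|x|\ge R.
\end{equation}
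If, in addition, $V$ is bounded below, then by conservation of energy every initial value in $\E$ gives a bounded solution.

\begin{theorem}\label{T1}
Assume \eqref{growth} and \eqref{loc}. For generic $W\in\W$, every bounded solution $u$ of \eqref{KG} admits a free wave $u_+$ with the following properties.

(i) In case (R) there is a stationary solution $\phi\in H^2(\R^n)$ such that, for every $\rho>0$,
\begin{equation}\label{convR}
\|\bu(t)-(\phi,0)\|_\rho+\|\bu(t)-\bu_+(t)-(\phi,0)\|_*\to0\quad\text{as }t\to\infty.
\end{equation}

(ii) In case (C), for every $\rho>0$,
\[
\inf_{\mathbf s\in\mathcal S}\Big(\|\bu(t)-\mathbf s\|_\rho+\|\bu(t)-\bu_+(t)-\mathbf s\|_*\Big)\to0\quad\text{as }t\to\infty.
\]
\end{theorem}

The second result is about real radial solutions in $\R^3$. Here \eqref{loc} is replaced by
\begin{equation}\label{rad}
\begin{array}{l}
V\text{ is radial in }x,\qquad V(x,u)=V_\infty(u)\text{ for }|x|\ge R,\\
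V_\infty(u)=O(u^4)\text{ as }u\to0.
\end{array}
\end{equation}
The examples $V=\pm u^4/4$ are admissible for every $R>0$. Let $\W_{\rm rad}$ be the space of all $W\in\W$ that are radial in $x$.

\begin{theorem}\label{T2}
Consider case (R) with $n=3$, and assume \eqref{growth} and \eqref{rad}. For generic $W\in\W_{\rm rad}$, every bounded radial solution of \eqref{KG} satisfies \eqref{convR} with some free wave $u_+$ and some stationary solution $\phi\in H^2(\R^3)$.
\end{theorem}

\begin{remark}
A.~I.~Komech conjectured the following for generic autonomous Hamiltonian field equations with a symmetry group $G$: every finite energy solution approaches, locally in space, the set of solutions that move along one-parameter subgroups of $G$. See the survey \cite{KKo}. Cases (R) and (C) correspond to the trivial group and to $U(1)$.

For Klein--Gordon equations, global attraction was proved by A.~I.~Komech and A.~A.~Komech for nonlinearities concentrated at one point \cite{KK07} or at finitely many points \cite{KK10}, and for a mean field interaction \cite{KK09}. There the nonlinearity is polynomial and depends on finitely many linear functionals of $u$, and the Titchmarsh convolution theorem is applied. For distributed nonlinearities, A.~Comech \cite{Co} showed that certain solutions have a single frequency if their time spectrum is assumed to be compact. For $m=0$ and $n=1$, attraction to stationary states is known \cite{K99}. The difficulty for $m>0$ is that the frequencies in $[-m,m]$ do not radiate.

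Apart from situations in which all solutions disperse, we know of no earlier theorem for $m>0$ that identifies the limits of all large solutions when a local nonlinearity acts on an open set.
\end{remark}

\begin{remark}
That generic nonlinearities destroy \emph{small} oscillations by radiation is the content of the Fermi golden rule theory of I.~M.~Sigal \cite{Si}, A.~Soffer and M.~I.~Weinstein \cite{SW}, and D.~Bambusi and S.~Cuccagna \cite{BC}. For large solutions to nonlinear Schr\"odinger equations, T.~Tao \cite{Ta} separated a free wave from a bound part, but the bound part was not identified. For the radial focusing cubic Klein--Gordon equation in $\R^3$, the dynamics is known for energies up to slightly above that of the ground state \cite{NS}, and for all energies if a damping term is added \cite{BRS}. Theorem \ref{T2} needs neither damping nor a restriction on the energy, but it needs the perturbation $W$.
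\end{remark}

\begin{remark}
Our regularity step has a counterpart in the paper \cite{KR} of Kmit and Recke. They show that non-resonant periodic solutions of autonomous 1D hyperbolic problems are smooth in time. Integration along characteristics gives a Fredholm property of the linearization. Invariance under time shifts then gives smoothness, by a theorem of E.~N.~Dancer \cite{Da}.

We prove a similar result for limit trajectories of \eqref{KG}, for which absence of radiation replaces non-resonance. The characteristics are those of the Lax--Phillips translation representation \cite{LP}, and incoming and outgoing parts are treated separately, as in Enss's method \cite{En}. Our linear problem is overdetermined and we need uniform bounds. We therefore use an estimate of Fredholm type and difference quotients in place of Dancer's theorem.

The fact that limit trajectories do not radiate is familiar from \cite{KK07,Ta}. Time regularity of bounded trajectories goes back to \cite{HS}, and it has been used for stabilization and unique continuation in \cite{JL,LL}. The main new step is Lemma \ref{key}, which turns time regularity into rigidity.
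\end{remark}

\begin{remark}
Genericity cannot be omitted. Let $a\in C_c^\infty(B)$ be such that $\La^2+a$ has an eigenvalue $\om^2\in(0,m^2)$, with eigenfunction $\psi$. In case (R) with $V=a(x)u^2/2$ and $W=0$, the solution $\psi(x)\cos\om t$ violates \eqref{convR}.
\end{remark}

\begin{remark}
Our results have three limitations. First, the proof gives no criterion for deciding whether a particular $W$ is good. Second, $W$ must be allowed to depend on $x$, so nothing is proved for translation invariant equations themselves. Third, we do not know whether $\|\cdot\|_*$ can be replaced by the norm of $\E$. By \eqref{convR}, the remainder $u-u_+-\phi$ tends to zero in $\dot H^1$ and in $L^p$ for $2<p\le6$, but we do not exclude that some energy accumulates at the wave number zero. This does not affect the conjecture, which is about local convergence.
\end{remark}

Theorem \ref{T1} is proved in Section \ref{S2}. Subsection \ref{S21} introduces non-radiating solutions, and Subsection \ref{S22} shows that they are smooth in time. Subsection \ref{S23} shows that generically they cannot oscillate, and Subsection \ref{S24} completes the proof. Section \ref{S3} adapts the argument to radial solutions. The linear theory is collected in the Appendix.

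\section{Proofs for localized nonlinearities}\label{S2}

Throughout this section \eqref{growth} and \eqref{loc} hold. We regard $u$ as a vector in $\R^d$, with $d=1$ or $d=2$. Unless stated otherwise, $i$ is the imaginary unit of the complexification $\C^d$. The norm and the scalar product of $L^2=L^2(\R^n;\C^d)$ are written $\|\cdot\|$ and $(\cdot,\cdot)$. With $\jb x:=(1+|x|^2)^{1/2}$, let $\HH$ be the space with norm $\|h\|_\HH:=\|\jb x^2h\|$. For functions of time we put
\[
\|h\|_\infty:=\sup_t\|h(t)\|,\qquad \|h\|_Y:=\sup_t\int_t^{t+1}\|h(s)\|_\HH\,ds.
\]
Let $\D$ be the dense subspace of $L^2$ defined by $\hat w\in C_c^\infty(\R^n\setminus\{0\})$.

We identify $\bu\in\E$ with $z:=\La u+i\de_tu\in L^2$. Then \eqref{KG} reads
\begin{equation}\label{first}
\de_tz=-i\La z+iN,\qquad N:=-f(x,u).
\end{equation}
Let $u$ and $\tilde u$ be solutions with $\|z\|_\infty,\|\tilde z\|_\infty\le K$. In the next two estimates the constants depend only on $K$, $V$ and a bound for $\|W\|_{C^2}$. Sobolev embedding gives
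\begin{equation}\label{N1}
\|f(x,u(t))\|_\HH\le C.
\end{equation}
Moreover, $\int_t^{t+1}\|u(s)\|_{L^{6q}}^q\,ds\le C$. For $n\le2$ this is Sobolev embedding again. For $n=3$ it follows from \eqref{N1} and the Strichartz estimate \cite{GV}
\[
\|u\|_{L^4(t,t+1;L^{12})}\le C\big(\|\bu(t)\|_\E+\|(\de_t^2-\Delta)u\|_{L^1(t,t+1;L^2)}\big).
\]
Hence H\"older's inequality yields
\begin{equation}\label{N2}
\|f(x,u(t))-f(x,\tilde u(t))\|_\HH\le b(t)\|u(t)-\tilde u(t)\|_{L^3(B)},\qquad \sup_t\int_t^{t+1}b\le C.
\end{equation}

\subsection{Non-radiating solutions}\label{S21}

Let $u$ solve \eqref{KG} on all of $\R$, with $\|z\|_\infty<\infty$. By Theorem \ref{app}, $e^{it\La}z(t)$ has weak limits $z_\pm$ as $t\to\pm\infty$, which we call the \emph{asymptotic states}. We say that $u$ is \emph{non-radiating} if $z_+=z_-=0$. This property is preserved by time shifts.

We shall see in Lemma \ref{reg} that non-radiating solutions are $C^1$. For $x_0\in B$, $c\in\R$ and $K\in\N$, let $\B(x_0,c,K)$ be the set of all $W\in\W$ for which \eqref{KG} has a non-radiating solution with
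\begin{equation}\label{bad}
\|z\|_\infty\le K,\qquad I(u)(0,x_0)=c,\qquad |\de_tI(u)(0,x_0)|\ge1/K.
\end{equation}
The theorems rest on the following lemma, whose proof occupies Subsection \ref{S23}.

\begin{lemma}\label{key}
Each set $\B(x_0,c,K)$ is closed and has empty interior in $\W$.
\end{lemma}

We first show how non-radiating solutions arise as limits.

\begin{lemma}\label{comp}
Let $W_j\to W$ in $C^2$, where $W_j,W\in\W$, and let $T_j\to\infty$, where $T_j=\infty$ is allowed. Let $z_j\in C(\R;L^2)$ satisfy $\|z_j\|_\infty\le K$ and $\de_tz_j=-i\La z_j+iN_j$, with
\[
N_j=-f_{V+W_j}(x,u_j)\ \text{ for }t>-T_j,\qquad N_j=0\ \text{ for }t<-T_j.
\]
Suppose that the asymptotic states $z_{j,\pm}$ tend weakly to zero. Then there is a non-radiating solution for $W$ such that, along a subsequence, $z_j(t)\wto z(t)$ for all $t$ and $N_j\to N$ in $L^1_{\rm loc}(\R;L^2)$.
\end{lemma}

\begin{proof}
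The derivatives $\de_tz_j$ are bounded in $H^{-1}$. By the Arzel\`a--Ascoli and Rellich theorems we may assume that $z_j(t)\wto z(t)$ for all $t$, and that $u_j\to u$ in $L^3_{\rm loc}(\R^n)$, locally uniformly in $t$. By \eqref{N2} and the convergence of $W_j$, the sequence $N_j$ is Cauchy in $L^1_{\rm loc}(\R;L^2)$. Its limit is $N=-f_{V+W}(x,u)$. Passing to the limit in Duhamel's formula shows that $z$ solves \eqref{first}.

Now write \eqref{weak} for $z_j$ and a fixed $w\in\D$. By \eqref{N1} and \eqref{decay}, the integrands are bounded by $C\jb s^{-2}$. Therefore
\[
(e^{it\La}z(t),w)=i\int_{\pm\infty}^t(e^{is\La}N(s),w)\,ds
\]
for both signs. Letting $t\to\pm\infty$ gives $z_\pm=0$.
\end{proof}

\subsection{Regularity in time}\label{S22}

\begin{lemma}\label{reg}
Let $u$ be non-radiating with $\|z\|_\infty\le K$, and let $j\ge1$. Then
\[
M_j:=\|\de_t^jz\|_\infty,\qquad \sup_t\|\de_t^jN(t)\|_\HH,\qquad \sup_t\|\de_t^{j-1}u(t)\|_{H^2}
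\]
are finite, with bounds depending only on $j$, $K$, $V$ and a bound for $\|W\|_{C^{j+1}}$. The norm of $u$ in $C^{1,1/2}(\R^{1+n})$ is bounded in terms of $K$, $V$ and a bound for $\|W\|_{C^4}$.
\end{lemma}

\begin{proof}
Let $z^\delta:=z(\cdot+\delta)-z$, and define $u^\delta$ and $N^\delta$ in the same way. Since the equation is autonomous, $z^\delta$ solves the linear problem of Corollary \ref{cor} with source $N^\delta$. Part (ii) of that corollary, \eqref{N2} and interpolation give
\[
\|z^\delta\|_\infty\le C\big(\sup_t\|u^\delta(t)\|_{L^3}+\|\La^{-1}z^\delta\|_\infty\big)\le\tfrac12\|z^\delta\|_\infty+C\|\La^{-1}z^\delta\|_\infty.
\]
By \eqref{first} we have $\|\La^{-1}z^\delta\|_\infty\le C|\delta|$. Hence $M_1\le C$. The equation $\La^2u=N-\de_t^2u$ now bounds $u$ in $H^2\subset L^\infty$. Consequently $\de_tN=-\de_uf(x,u)\de_tu$ is bounded in $\HH$. This settles the case $j=1$.

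Let $j\ge2$, and suppose the claim is known for all smaller orders. Then
\begin{equation}\label{known}
\de_t^\nu u\ \text{ is bounded in }\
\begin{cases}
L^2&\text{for }\nu\le j,\\
H^1&\text{for }\nu\le j-1,\\
H^2\subset L^\infty&\text{for }\nu\le j-2.
\end{cases}
\end{equation}
For almost every $x$ the chain rule expresses $\de_t^j[f(x,u)]$ as a linear combination of terms
\begin{equation}\label{chain}
\de_u^lf(x,u)\big(\de_t^{j_1}u,\dots,\de_t^{j_l}u\big),\qquad j_1\ge\dots\ge j_l\ge1,\quad j_1+\dots+j_l=j.
\end{equation}
If $j\ge3$, only the first factor can have order greater than $j-2$. We estimate it in $L^2$ and the others in $L^\infty$. If $j=2$, there is also the product of two factors $\de_tu$, for which we use $H^1\subset L^4$. All terms are supported in $\bar B$, so $\de_t^jN$ is bounded in $\HH$. Corollary \ref{cor}(iii) now bounds $M_j$, and the equation
\[
\La^2\de_t^{j-1}u=\de_t^{j-1}N-\de_t^{j+1}u
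\]
bounds $\de_t^{j-1}u$ in $H^2$. This completes the induction.

The case $j=3$ bounds $u$ and $(\de_t^2+\Delta)u=2\de_t^2u+m^2u-N$ in $L^\infty(\R^{1+n})$. The last assertion follows from interior estimates for the Laplacian.
\end{proof}

\subsection{Proof of Lemma \ref{key}}\label{S23}

Let $W_j\in\B:=\B(x_0,c,K)$ converge to $W$. By Lemmas \ref{comp} and \ref{reg}, a subsequence of the corresponding solutions converges in $C^1_{\rm loc}$ to a non-radiating solution for $W$. This solution satisfies \eqref{bad}. Hence $\B$ is closed.

Suppose now that $W$ is an interior point of $\B$, and write $f=f_{V+W}$. Then $W+W'\in\B$ for all $W'\in\W$ that are small in some norm $C^{l_0}$. Choose $J\in\N$ so large that
\[
\kappa:=J-1-\frac n2\ge\max\{l_0,4\}.
\]
Fix a nonzero function $\Psi\ge0$ in $C_c^\infty(\{|y|<1\}\times(-1,1))$, and put
\[
W_\la(x,s):=\la^{-\kappa-1}\Psi\big(\la(x-x_0),\la(s-c)\big).
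\]
The corresponding nonlinearity is
\[
g_\la(x,u)=\la^{-\kappa}(\de_s\Psi)\big(\la(x-x_0),\la(I(u)-c)\big)\nabla I(u).
\]
For large $\la$ we have $W_\la\in\W$, and $W_\la\to0$ in $C^{l_0}$ and in $C^4$. Thus, for all large $\la$, the equation with nonlinearity $f+g_\la$ has a non-radiating solution $u=u_\la$ satisfying \eqref{bad}. We put $p=p_\la:=I(u_\la)$. From now on, constants do not depend on $\la$.

\medskip\noindent\emph{Step 1. Bounds for the time derivatives.} We claim that
\begin{equation}\label{bounds}
M_j\le C\ \ (j\le J-1),\qquad M_J\le C\la^{1/2},\qquad \sup_t\|\de_t^{J+1}[f(x,u)]\|_\HH\le C\la^{1/2}.
\end{equation}
By Lemma \ref{reg}, all these quantities are finite, the bounds of order $j=1$ are uniform in $\la$, and $u$ is bounded in $C^{1,1/2}$. We repeat the induction of that lemma. Only the terms \eqref{chain} with $g_\la$ in place of $f$ need attention. With $B_\la:=\{|x-x_0|<1/\la\}$ we have
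\[
|\de_u^lg_\la(x,u)|\le C\la^{l-\kappa}\mathbf 1_{B_\la}(x).
\]
If $l\le2$, this is bounded, and the term is estimated as before. If $l\ge3$, all factors have order at most $j-2$ and are bounded by \eqref{known}. The norm of the term in $\HH$ is then at most
\[
C\la^{l-\kappa-n/2}=C\la^{l+1-J}.
\]
This is bounded for $l\le J-1$. Hence the bounds of Lemma \ref{reg} are uniform in $\la$ for $j\le J-1$.

For $j=J$ only the term with $l=J$ remains. Its modulus is at most
\begin{equation}\label{top}
C\la^{J-\kappa}|\de_tp|^J\,\mathbf 1_{\{|p-c|\le1/\la\}}\mathbf 1_{B_\la}+C\la^{J-1-\kappa}\mathbf 1_{B_\la}.
\end{equation}
The second summand is bounded in $\HH$. For the first, let $\vartheta$ be the primitive of $\mathbf 1_{[c-1/\la,c+1/\la]}$ that vanishes at $c$, so that $|\vartheta|\le1/\la$. The functions $\de_tp$ and $\de_t^2p$ are bounded. Hence, for every $x$,
\[
\int_t^{t+1}(\de_tp)^2\,\mathbf 1_{\{|p-c|\le1/\la\}}
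=\Big[\vartheta(p)\,\de_tp\Big]_t^{t+1}-\int_t^{t+1}\vartheta(p)\,\de_t^2p\le\frac C\la.
\]
So the norm of the first summand of \eqref{top} in $L^2((t,t+1)\times\R^n)$ is at most
\[
C\la^{J-\kappa}\la^{-n/2}\la^{-1/2}=C\la^{1/2}.
\]
Thus $\|\de_t^JN\|_Y\le C\la^{1/2}$, and Corollary \ref{cor}(iii) gives $M_J\le C\la^{1/2}$.

Finally, consider \eqref{chain} for $f$ and $j=J+1$. The first factor has $L^2$ norm at most $C\la^{1/2}$. The others have order at most $(J+1)/2\le J-2$ and are bounded. This proves \eqref{bounds}.

\medskip\noindent\emph{Step 2. The radiation due to $f$ is negligible.} Take a scalar function $w\in\D$ and put $w_\la(x):=\la^{n/2}w(\la(x-x_0))$. Corollary \ref{cor}(i), applied to each component, gives
\begin{equation}\label{balance}
\int_\R\big(e^{it\La}g_\la(x,u),w_\la\big)\,dt=-\int_\R\big(e^{it\La}f(x,u),w_\la\big)\,dt.
\end{equation}
On the right we integrate by parts $J+1$ times in $t$. This puts the derivatives on $f(x,u)$ and replaces $w_\la$ by $\La^{-J-1}w_\la$. The boundary terms vanish by \eqref{decay}. We have
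\[
(\La^{-J-1}w_\la)(x)=\la^{-J-1}\la^{n/2}\big((m^2\la^{-2}-\Delta)^{-(J+1)/2}w\big)(\la(x-x_0)),
\]
and the functions in the last bracket are bounded in the Schwartz space. Hence $\|\La^{-J-1}w_\la\|_\HH\le C\la^{-J-1}$. For large $\la$ we can use \eqref{decay} with one fixed cutoff. Together with \eqref{bounds} this shows that
\begin{equation}\label{noise}
\la^J\int_\R\big(e^{it\La}g_\la(x,u),w_\la\big)\,dt=O(\la^{-1/2}).
\end{equation}

\medskip\noindent\emph{Step 3. The radiation due to $g_\la$ is not.} Along a sequence $\la\to\infty$ we may assume that
\[
u_\la(0,x_0)\to u_*,\qquad (\de_tp_\la,\nabla p_\la)(0,x_0)\to(\alpha,\beta).
\]
This sequence does not depend on $w$. By \eqref{bad} we have $\alpha\ne0$. Since $\de_tp=\nabla I(u)\cdot\de_tu$, it follows that $\nabla I(u_*)\ne0$.

Substitute $t=\sigma/\la$ and $x=x_0+y/\la$ in \eqref{noise}. As $J-\kappa+n/2-(n+1)=0$, the left side becomes
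\[
\iint(\de_s\Psi)\big(y,\la(p_\la-c)\big)\,\nabla I(u_\la)\,\overline{w^\la(\sigma,y)}\,dy\,d\sigma,
\qquad w^\la(\sigma,\cdot):=e^{-i\sigma(m^2\la^{-2}-\Delta)^{1/2}}w.
\]
Here $p_\la$ and $u_\la$ are evaluated at $(\sigma/\la,x_0+y/\la)$. The $C^{1,1/2}$ bound and \eqref{bad} give
\[
\la(p_\la-c)\to\alpha\sigma+\beta\cdot y,\qquad u_\la\to u_*
\]
pointwise in $(\sigma,y)$. Two integrations by parts in the radial variable of the Fourier integral for $w^\la$ show that $|w^\la(\sigma,y)|\le C\jb\sigma^{-2}$ for $|y|\le1$. By dominated convergence and \eqref{noise},
\[
\iint(\de_s\Psi)(y,\alpha\sigma+\beta\cdot y)\,\overline{(e^{-i\sigma|D|}w)(y)}\,dy\,d\sigma=0.
\]
The first factor has compact support, because $\alpha\ne0$. Since $w\in\D$ is arbitrary, for every $\xi\ne0$ we get
\begin{align*}
0&=\iint(\de_s\Psi)(y,\alpha\sigma+\beta\cdot y)\,e^{i(\sigma|\xi|-y\cdot\xi)}\,dy\,d\sigma\\
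&=-\frac{i|\xi|}\alpha\iint\Psi(y,\alpha\sigma+\beta\cdot y)\,e^{i(\sigma|\xi|-y\cdot\xi)}\,dy\,d\sigma.
\end{align*}
But the last integral tends to $|\alpha|^{-1}\int\Psi>0$ as $\xi\to0$. This contradiction proves Lemma \ref{key}. \qed

\subsection{Proof of Theorem \ref{T1}}\label{S24}

\begin{lemma}\label{rigid}
For generic $W$, every non-radiating solution is stationary in case (R) and is a solitary wave in case (C).
\end{lemma}

\begin{proof}
By Lemma \ref{key}, a generic $W$ lies in none of the sets $\B(x_0,c,K)$ with rational $x_0$ and $c$. Let $u$ be non-radiating for such a $W$. We claim that
\begin{equation}\label{const}
\de_tI(u)=0\quad\text{on }\R\times B.
\end{equation}
Otherwise there is a rational point $x_0\in B$ such that $\de_tI(u)(\cdot,x_0)\ne0$ on some interval. On this interval $I(u)(\cdot,x_0)$ takes a rational value $c$. A time shift of $u$ then satisfies \eqref{bad} for large $K$, which is impossible.

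In case (R), \eqref{const} implies that $N$ does not depend on $t$. Corollary \ref{cor}(i) gives $z(\cdot+\delta)-z=0$ for all $\delta$, so $u$ is stationary.

In case (C), \eqref{const} implies $N=-a(x)u$, with a bounded real function $a$ that vanishes outside $B$. Corollary \ref{cor}(iii) gives $M_j\le CM_{j-1}$, with $C$ independent of $j$. The equation then yields $\sup_t\|\de_t^ju\|_{H^2}\le C^{j+1}$. For the rest of this proof we view $u$ as a $\C$-valued function. It extends to an entire function of $t$ of exponential type, with values in $H^2(\R^n)$.

Put $\phi:=u(0,\cdot)$. If $\phi=0$ in $B$, then $N=0$ by \eqref{const}, and hence $u=0$. Otherwise choose a ball $B'\subset B$ on which $|\phi|$ has a positive lower bound. For $x\in B'$, \eqref{const} and analytic continuation give
\[
u(t,x)\,\overline{u(\bar t,x)}=|\phi(x)|^2\quad\text{for all }t\in\C.
\]
So $u(\cdot,x)$ has no zeros, has exponential type, and has constant modulus on $\R$. Hence $u(t,x)=e^{-i\om(x)t}\phi(x)$, where $\om=i\de_tu(0,\cdot)/\phi\in H^1(B')$ is real. The gradient
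\[
\nabla u=e^{-i\om t}(\nabla\phi-it\phi\nabla\om)
\]
is bounded in $L^2(B')$ for $t\in\R$. Therefore $\om$ is constant on $B'$.

The function $v(s,x):=(\de_tu+i\om u)(is,x)$, $s\in\R$, vanishes on $\R\times B'$ and solves
\[
\de_s^2v+\Delta v=(m^2+a)v\quad\text{in }\R^{1+n}.
\]
A solution of $|\Delta v|\le C|v|$ on a connected open set that vanishes on an open subset is zero \cite{Ar}. Thus $v=0$, and $u=e^{-i\om t}\phi$ everywhere.
\end{proof}

\begin{lemma}\label{finite}
In case (R), for generic $W$, every bounded subset of $H^1$ contains only finitely many stationary solutions.
\end{lemma}

\begin{proof}
This is a standard transversality argument. Let $W_j\to W$ in $C^2$, and let $\phi_j$ be stationary solutions for $W_j$ with $\|\phi_j\|_{H^1}\le K$. From $\phi_j=-\La^{-2}f_{V+W_j}(x,\phi_j)$ we see first that $\phi_j$ is bounded in $H^2$, and then that a subsequence converges in $H^2$. Call $\phi$ degenerate if $\La^2+\de_uf(x,\phi):H^2\to L^2$ is not invertible. The set $\B_K$ of all $W$ that have a degenerate stationary solution with $\|\phi\|_{H^1}\le K$ is therefore closed for the $C^2$ norm. For $W\notin\B_K$, the stationary solutions of norm at most $K$ form a compact discrete set. It remains to show that $\B_K$ has empty interior.

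Fix $W$ and $l\ge2$, and let $\Gamma$ be the closure of $C_c^\infty(B)$ in $C^l$. The perturbation $\gamma(x)\arctan s$ of $W$ leads to the smooth map
\[
\Phi:H^2\times\Gamma\to L^2,\qquad \Phi(\phi,\gamma):=\La^2\phi+f(x,\phi)+\frac{\gamma}{1+\phi^2},
\]
between spaces of real functions. The operator $\de_\phi\Phi$ is self-adjoint and Fredholm of index zero. A function orthogonal to the range of $D\Phi$ lies in the kernel of $\de_\phi\Phi$ and vanishes in $B$. By unique continuation it is zero, so $D\Phi$ is onto.

The parametric Sard--Smale theorem \cite{Sm,ST} states that in this situation, for a dense set of $\gamma\in\Gamma$, the operator $\de_\phi\Phi$ is invertible at every zero of $\Phi(\cdot,\gamma)$. By the compactness argument above, this persists for the zeros of norm at most $K$ when $\gamma$ is slightly changed in $\Gamma$. So there are $\gamma\in C_c^\infty(B)$, arbitrarily small in $C^l$, with $W+\gamma\arctan s\notin\B_K$. Since $l$ is arbitrary, the lemma follows.
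\end{proof}

We can now prove Theorem \ref{T1}. Let $W$ be as in Lemma \ref{rigid} and, in case (R), as in Lemma \ref{finite}. Let $u$ be a bounded solution. For $t<0$ we put $z(t):=e^{-it\La}z(0)$ and $N(t):=0$. Let $z_\pm$ be the asymptotic states, and let $u_+$ be the free wave that corresponds to $e^{-it\La}z_+$.

Take any sequence $t_j\to\infty$. The asymptotic states of $z(t_j+\cdot)$ are $e^{-it_j\La}z_\pm$, and they tend weakly to zero. By Lemma \ref{comp}, along a subsequence,
\[
z(t_j+t)\wto\tilde z(t),\qquad N(t_j+\cdot)\to\tilde N\ \text{ in }L^1_{\rm loc}(\R;L^2),
\]
where $\tilde z$ is a non-radiating solution. By Lemma \ref{rigid}, it is stationary in case (R) and a solitary wave in case (C).

For any cutoff $Q$, formula \eqref{repr} gives
\[
\T Q\big(z(t_j)-e^{-it_j\La}z_+\big)=(\G N)(t_j)+\mathbf 1_{\tau<0}\,\T Qe^{-it_j\La}(z_--z_+).
\]
The last term is the restriction to $\tau<0$ of a fixed $L^2$ function shifted to the right by $t_j$. It therefore tends to zero. By \eqref{Gest} and \eqref{N1}, $(\G N)(t_j)$ converges strongly to $(\G\tilde N)(0)=\T Q\tilde z(0)$. Hence the bounded sequence
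\[
r_j:=z(t_j)-e^{-it_j\La}z_+-\tilde z(0)
\]
satisfies $\|Qr_j\|\to0$ for every cutoff $Q$. If the symbol of $Q$ equals $1$ for $|\xi|\ge\varepsilon$, then
\[
\||D|\La^{-1}r_j\|\le\|Qr_j\|+\frac\varepsilon m\|r_j\|.
\]
So $\|r_j\|_*\to0$.

Next, a weakly null sequence with Fourier supports in a fixed ball tends to zero in each seminorm $\|\cdot\|_\rho$. This applies to $(1-Q)r_j$, and to $e^{-it_j\La}w$ for $w\in\D$. Approximating $z_+$ by elements of $\D$, we conclude that $\|z(t_j)-\tilde z(0)\|_\rho\to0$.

Since the sequence $t_j$ was arbitrary, (ii) is proved. In case (R), the weak limit points of the bounded continuous curve $z(t)$, $t\to\infty$, form a weakly connected set. This set consists of stationary states, so it is finite by Lemma \ref{finite}. Hence it is a single point, and (i) follows. \qed

\section{Proofs for radial solutions}\label{S3}

Now let $n=3$, consider case (R), and assume \eqref{growth} and \eqref{rad}. All solutions and perturbations are radial. The test functions $w\in\D$ need not be.

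\subsection{Estimates outside the ball}

Inside $B$ nothing changes. Outside $B$ we use the inequality of W.~Strauss \cite{St},
\begin{equation}\label{strauss}
|v(x)|\le C|x|^{-1}\|v\|_{H^1}\quad\text{for radial }v\in H^1(\R^3).
\end{equation}
For $|x|\ge R$ and bounded $u$, assumption \eqref{rad} gives $|\de_u^lf(x,u)|\le C|u|^{\max\{3-l,0\}}$.

\begin{lemma}\label{radlem}
Lemmas \ref{comp}, \ref{reg} and \ref{finite} hold for radial solutions and $W\in\W_{\rm rad}$. So does Lemma \ref{key} with $x_0=0$.
\end{lemma}

\begin{proof}
By \eqref{strauss}, for $|x|\ge R$ we have
\[
|f(x,u)|\le C|x|^{-2}|u|,\qquad |f(x,u)-f(x,\tilde u)|\le C|x|^{-2}|u-\tilde u|.
\]
Thus \eqref{N1} holds, and \eqref{N2} holds with the additional term $C\|u-\tilde u\|$ on the right. In the first step of Lemma \ref{reg} this term contributes at most $C\|\La^{-1}z^\delta\|_\infty$, which is harmless. In Lemmas \ref{comp} and \ref{finite} we need convergence of the nonlinear terms only in $L^2$. Outside $B$ it follows from the local convergence of the solutions and the factor $|x|^{-2}$.

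Outside $B$, each term \eqref{chain} is bounded by $C|\de_t^{j_1}u|$ times a product of at least two further factors $|\de_t^\nu u|$ with $0\le\nu\le j/2$. These factors are bounded in $H^1$. This also holds, uniformly in $\la$, for $j=J+1$ in Subsection \ref{S23}. By \eqref{strauss}, the term is at most $C|x|^{-2}|\de_t^{j_1}u|$. So the part outside $B$ contributes at most $C\|\de_t^{j_1}u\|$ to its norm in $\HH$. Hence Lemma \ref{reg} and the bounds \eqref{bounds} remain valid.

In Subsection \ref{S23} we take $x_0=0$ and a function $\Psi$ that is radial in $y$. Then $W_\la\in\W_{\rm rad}$, and Steps 2 and 3 are unchanged. In Lemma \ref{finite} we use spaces of radial functions. The operator $\de_\phi\Phi$ is still Fredholm of index zero, because $\de_uf(x,\phi(x))\to0$ as $|x|\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

By Lemma \ref{radlem}, a generic $W\in\W_{\rm rad}$ lies in none of the sets $\B(0,c,K)$ with rational $c$. As in the proof of \eqref{const}, every radial non-radiating solution then satisfies $\de_tu(t,0)=0$ for all $t$.

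Put $v(t,r):=r\,\de_tu(t,r)$ for $r=|x|\ge0$. All time derivatives of $u$ are bounded in $H^2(\R^3)$, so all time derivatives of $v$ are bounded in $H^2(0,\infty)$. The function $v$ solves
\[
\de_r^2v-\de_t^2v=\big(m^2+\de_uf(x,u)\big)v,\qquad v(t,0)=0,\quad \de_rv(t,0)=\de_tu(t,0)=0.
\]
This is a Cauchy problem for a 1D wave equation with a bounded potential, in which $r$ plays the role of time. Hence $v=0$, and $u$ is stationary.

The final argument of Subsection \ref{S24} used only this fact, \eqref{N1}, and Lemmas \ref{comp} and \ref{finite}. It therefore proves Theorem \ref{T2}. \qed

\section{Appendix}

A \emph{cutoff} is an operator $Q=\chi(|D|)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ near $0$, and $\chi=1$ near infinity. Constants may depend on $Q$. With $k=k(\om):=(\om^2-m^2)^{1/2}$ and the unitary Fourier transform, define
\[
(\T w)(\tau,\theta):=(2\pi)^{-1/2}\int_m^\infty e^{i\tau\om}\,\hat w(k\theta)\,(k^{n-2}\om)^{1/2}\,d\om,\qquad \tau\in\R,\ \theta\in S^{n-1}.
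\]
Since $d\xi=k^{n-2}\om\,d\om\,d\theta$, the map $\T$ is an isometry from $L^2$ into $L^2(\R\times S^{n-1})$. We suppress the variable $\theta$. Clearly
\[
(\T e^{-it\La}w)(\tau)=(\T w)(\tau-t).
\]
In particular, $e^{-it\La}w\wto0$ as $t\to\pm\infty$.

\begin{lemma}\label{weight}
For $h,w\in\HH$ we have $\|\jb\tau^2\T Qh\|\le C\|h\|_\HH$ and
\begin{equation}\label{decay}
|(e^{it\La}Qh,Qw)|\le C\jb t^{-2}\|h\|_\HH\|w\|_\HH.
\end{equation}
\end{lemma}

\begin{proof}
We must estimate $F:=\chi(k)\hat h(k\theta)(k^{n-2}\om)^{1/2}$ and $\de_\om^2F$ in $L^2(d\om\,d\theta)$. The function $F$ vanishes near $\om=m$, and $\de_\om=(\om/k)\de_k$. On the support of $\chi$, the functions $\chi$, $\om/k$ and $\de_k\log(k^{n-2}\om)$ are bounded together with their derivatives. Therefore
\[
|F|+|\de_\om^2F|\le C(k^{n-2}\om)^{1/2}\sum_{\nu\le2}|\nabla^\nu\hat h(k\theta)|,
\]
which gives the first estimate. The second follows from it and from $\jb t\le\sqrt2\,\jb{\tau+t}\jb\tau$.
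\end{proof}

If $w\in\D$, we can choose $Q$ with $Qw=w$. Then \eqref{decay} is an estimate for $(e^{it\La}h,w)$.

For $h\in L^\infty(\R;\HH)$ put $\eta(t,\cdot):=i\T Qh(t)$. We integrate along the characteristics of $\de_t+\de_\tau$, in the direction leading away from $\tau=0$:
\[
(\G h)(t,\tau):=
\begin{cases}
\displaystyle\int_{-\infty}^0\eta(t+s,\tau+s)\,ds&\text{for }\tau<0,\\[3mm]
\displaystyle-\int_0^\infty\eta(t+s,\tau+s)\,ds&\text{for }\tau>0.
\end{cases}
\]
In both integrals $|\tau+s|\ge|s|$. Hence Lemma \ref{weight} gives
\begin{equation}\label{Gest}
\|(\G h)(t)\|\le\int_\R\min\big\{\|h(t+s)\|,\ C\jb s^{-2}\|h(t+s)\|_\HH\big\}\,ds\le C\|h\|_Y.
\end{equation}

\begin{theorem}\label{app}
Let $h\in L^\infty(\R;\HH)$, and let $z\in C(\R;L^2)$ be a bounded solution of $\de_tz=-i\La z+ih$. Then $e^{it\La}z(t)$ has weak limits $z_\pm$ as $t\to\pm\infty$. For $w\in\D$,
\begin{equation}\label{weak}
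(e^{it\La}z(t),w)=(z_\pm,w)+i\int_{\pm\infty}^t(e^{is\La}h(s),w)\,ds.
\end{equation}
For every cutoff $Q$,
\begin{equation}\label{repr}
\T Qz(t)=(\G h)(t)+\mathbf 1_{\tau<0}\,\T Qe^{-it\La}z_-+\mathbf 1_{\tau>0}\,\T Qe^{-it\La}z_+.
\end{equation}
\end{theorem}

\begin{proof}
For $w\in\D$, the derivative of $(e^{it\La}z(t),w)$ is $i(e^{it\La}h(t),w)$, which is integrable by \eqref{decay}. As $z$ is bounded and $\D$ is dense, the weak limits exist and \eqref{weak} holds. Duhamel's formula reads
\[
\T Qz(t)=\T Qe^{-it\La}\big(e^{it_0\La}z(t_0)\big)+\int_{t_0-t}^0\eta(t+s,\cdot+s)\,ds.
\]
Restrict this to $\tau<0$ and let $t_0\to-\infty$. Then restrict it to $\tau>0$ and let $t_0\to+\infty$. In each case the first term converges weakly and the integral converges strongly. This gives \eqref{repr}.
\end{proof}

\begin{corollary}\label{cor}
In the situation of Theorem \ref{app}, let $z_+=z_-=0$.

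(i) We have $\int_\R(e^{it\La}h(t),w)\,dt=0$ for all $w\in\D$. If $h=0$, then $z=0$.

(ii) We have $\|z\|_\infty\le C\big(\|h\|_Y+\|\La^{-1}z\|_\infty\big)$.

(iii) If $h\in W^{j,\infty}(\R;\HH)$ and $z\in W^{j-1,\infty}(\R;L^2)$ for some $j\ge1$, then $z\in W^{j,\infty}(\R;L^2)$ and
\[
\|\de_t^jz\|_\infty\le C\big(\|\de_t^jh\|_Y+\|\de_t^{j-1}h\|_\infty+\|\de_t^{j-1}z\|_\infty\big),
\]
with $C$ independent of $j$.
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{weak}. Fix a cutoff $Q$. By \eqref{repr} we have $\T Qz=\G h$, and $\La(1-Q)$ is bounded on $L^2$. Together with \eqref{Gest} this gives (ii).

The operator $\G$ commutes with time shifts. Hence $Qz\in W^{j,\infty}(\R;L^2)$ and $\T Q\de_t^jz=\G\de_t^jh$. For the remaining part, the equation gives
\[
\de_t^j(1-Q)z=-i\La(1-Q)\de_t^{j-1}z+i(1-Q)\de_t^{j-1}h.
\]
Part (iii) follows from these two identities and \eqref{Gest}.
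\end{proof}

\end{document}
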